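\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Bs}{Bs}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
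\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\title{Stability thresholds of cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the stability threshold $\delta$ of every klt cubic hypersurface of dimension at least three. It is the minimum of an explicit function of the Hilbert--Mumford weights of the equation and a constant larger than one, which comes from blowing up a point. Below this constant, every divisor computing $\delta$ is induced by a one-parameter subgroup of the projective linear group. The equivalence of K-stability and GIT stability for cubics is the special case which compares $\delta$ with $1$.
\end{abstract}

\maketitle

\section{Introduction}

The K-stability of a $\bQ$-Fano variety $X$ is measured by its stability threshold $\delta(X)$, introduced in \cite{FO18, BJ20}. The variety is K-semistable when $\delta(X)\geq 1$ and K-stable when $\delta(X)>1$. When $\delta(X)<1$, the divisors computing $\delta(X)$ give the optimal destabilizations of $X$ \cite{BLZ22, LXZ22}.

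For cubic hypersurfaces, the position of $\delta(X)$ relative to $1$ is decided by geometric invariant theory. That K-(semi/poly)stability agrees with GIT (semi/poly)stability was proved for surfaces in \cite{OSS16}, for threefolds in \cite{LX19}, and for fourfolds by Y.~Liu \cite{Liu22}. It is now known in all dimensions. By \cite{SS17} it follows from the ODP gap conjecture, a proof of which is given in \cite{OAI26}. Direct proofs are due to Kong--Shen--Zhao--Zhao and to Pan--Wu; see the account by K.~Liu and H.~Xu \cite[\S1.3 and Chapter 2]{LX26}, who give another proof that K-polystable limits of smooth cubics are cubics. These results do not give the value of $\delta(X)$ on either side of $1$, and they do not identify the optimal destabilizations. For cubic surfaces the values were computed case by case in \cite[Corollary 4.15]{AZ22} and \cite{Den23}.

In this paper we show that GIT determines $\delta(X)$ itself, for every cubic. Let $X=(f=0)\subset\bP^{n+1}$ be a cubic hypersurface. A \emph{weight system} $w$ consists of homogeneous coordinates $x_0,\dots,x_{n+1}$ and rational numbers $w_i$ with $\min_i w_i=0$. We write $|w|=\sum w_i$. For a polynomial $h$, let $w(h)$ be the least weight of a monomial of $h$, and let $\ini_w h$ be the sum of the terms of that weight. Put
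\[
\rho(X):=\min_{w\colon w(f)>0}\frac{|w|}{w(f)}.
\]
The minimum exists, since there are finitely many sets of cubic monomials and each gives finitely many linear programs. This number is a variant of Derksen's $G$-stable rank \cite{Der22}. By the Hilbert--Mumford criterion, $X$ is GIT semistable (resp.\ stable) if and only if $\rho(X)\geq\frac{n+2}{3}$ (resp.\ $>$). Finally, put $n_X=n$ if $X$ is smooth and $n_X=n-1$ if $X$ is singular.

\begin{thm}\label{thm:main}
Let $X\subset\bP^{n+1}$ be a cubic hypersurface with $n\geq 3$. Then $X$ is klt if and only if $\rho(X)>1$, and in this case
\[
\delta(X)=\frac{n+1}{n-1}\cdot\min\left\{\frac{3\rho(X)-3}{3\rho(X)-1},\ \frac{2n_X}{2n_X+3}\right\}.
\]
\end{thm}

The first term contributes exactly $1$ when $\rho(X)=\frac{n+2}{3}$. The second contributes
\[
\delta_{\rm pt}(X):=\frac{2n(n+1)}{(n-1)(2n+3)}\ \text{ if $X$ is smooth},\qquad
\delta_{\rm pt}(X):=\frac{2n+2}{2n+1}\ \text{ if $X$ is singular},
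\]
which is larger than $1$. Below this value we also describe the minimizers.

\begin{thm}\label{thm:linear}
Let $X=(f=0)$ be a klt cubic of dimension $n\geq 3$ with $\delta(X)<\delta_{\rm pt}(X)$, and let $E$ be a prime divisor over $X$ computing $\delta(X)$. Then the degeneration of $X$ induced by $E$ is the degeneration to the klt cubic $(\ini_w f=0)$, for a weight system $w$ computing $\rho(X)$.
\end{thm}

\begin{cor}\label{cor:main}
Let $X$ be a cubic hypersurface of dimension $n\geq 3$.
\begin{enumerate}
\item $X$ is K-(semi/poly)stable if and only if it is GIT (semi/poly)stable.
\item If $X$ is klt and K-unstable, then every special degeneration computing $\delta(X)$ is induced by a one-parameter subgroup of $\mathrm{PGL}_{n+2}$.
\item If $X$ is singular and has only ordinary double points, then $\delta(X)=\frac87$ for $n=3$ and $\delta(X)=\frac{10}{9}$ for $n=4$.
\end{enumerate}
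\end{cor}

Part (1) is the known result recalled above. Our proof uses neither local volumes nor the properness of K-moduli.

The proof goes as follows. If $\delta(X)<\delta_{\rm pt}(X)$, then \cite{LXZ22} gives a divisor $E$ computing $\delta(X)$ and degenerating $X$ to a $\bQ$-Fano variety $Y$. As in \cite{Liu22}, we study the limit $|L_Y|$ of the hyperplane system, and we must show that its image $W\subset\bP^{n+1}$ is a cubic. The difficulty is that $Y$ need not be K-semistable. By perturbing $E$ we obtain a substitute, an inequality twisted by a subsystem of $|L_Y|$ with coefficient $(n-1)(1-\delta(X))$. For $\delta(X)\leq 1$ this is close to results of \cite{BLZ22}. For $\delta(X)>1$ the coefficient is negative.

We first show that $W$ is a hypersurface. When $\delta(X)\geq 1$, or when $\dim W=n-1$, we use convexity estimates on Okounkov bodies. In the remaining case we use a slope inequality to show that $W$ has minimal degree. For K-polystable limits this last strategy appears in \cite[Chapter 2]{LX26}, and the slope inequality is a twisted version of a theorem of Druel--Guenancia--P\u{a}un \cite{DGP24}. If $W$ is a quadric, we show that $Y$ is a $(2,3)$ complete intersection in $\bP(1^{n+2},2)$. Such varieties also appear in \cite[Chapter 2]{LX26}, where K-semistability excludes them. Here we instead compare $E$ with a new weight system, and this comparison produces the constant $\delta_{\rm pt}(X)$.

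\section{Stability thresholds and weights}

We work over $\bC$ and use the terminology of \cite{KM98}.

\subsection{Divisors computing the stability threshold}

Let $L$ be an ample $\bQ$-Cartier divisor on an $n$-dimensional klt projective variety $Y$, and let $u$ be a divisorial valuation. We write $A_Y(u)$ for the log discrepancy, $S_m(L;u)$ for the largest value of $u$ on an $m$-basis type divisor of $L$, and $S(L;u)=\lim_m S_m(L;u)$. We use two facts from \cite{BJ20}. First,
\begin{equation}\label{eq:TS}
u(D)\leq (n+1)S(L;u)\qquad\text{for all } 0\leq D\sim_{\bQ}L.
\end{equation}
Second, for each $\epsilon>0$ we have $S_m(L;u)\leq(1+\epsilon)S(L;u)$ for all $u$, once $m$ is large and divisible. For a linear system $I$, let $u(I)$ be the least value of $u$ on its members. The stability threshold of a $\bQ$-Fano variety is $\delta(X)=\inf_v A_X(v)/S(-K_X;v)$, and it is defined in the same way for log Fano pairs.

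\begin{thm}\label{thm:known}
Let $X$ be an $n$-dimensional $\bQ$-Fano variety.
\begin{enumerate}
\item \cite{FO18, BJ20, LXZ22} $X$ is K-semistable (resp.\ K-stable) if and only if $\delta(X)\geq1$ (resp.\ $>1$).
\item \cite{LWX21} If $X$ is K-semistable, then it is K-polystable if and only if all its K-semistable special degenerations are isomorphic to $X$.
\item \cite[Theorems 1.1, 1.2 and 4.2, and Section 3]{LXZ22} If $\delta(X)<\frac{n+1}{n}$, then $\delta(X)$ is rational and is computed by a prime divisor over $X$. Every such divisor has a finitely generated associated graded ring and induces a special test configuration.
\end{enumerate}
\end{thm}

\subsection{Okounkov bodies}

We refer to \cite{LM09, KK12, BC11}. Fix local coordinates at a point of a smooth birational model of $Y$, and a monomial order. The exponent $\nu(h)\in\bZ^n$ of the lowest term of $h$ is a valuation. Regard the sections $h$ of $mL$ as rational functions. As $m\to\infty$, the points $\nu(h)/m$ equidistribute in their closed convex hull $\Delta$, the Okounkov body. We use $n!$ times the Lebesgue measure, so that $\Delta$ has mass $L^n$, and we write $\langle g\rangle$ for the mean of a function $g$ on $\Delta$.

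A divisorial valuation $u$ has a concave transform $g_u$ on the interior of $\Delta$. This is the least concave function with $g_u(\nu(h)/m)\geq u(h)/m$ for all $h$. Its mean $\langle g_u\rangle$ is the limit of the averages of $u/m$ over bases compatible with $u$. If $u$ is a linear function of $\nu$, then $g_u$ is this linear function.

\begin{lem}\label{lem:convex}
Let $\Delta\subset\bR^n$ be a convex body. Let $U(t)$ be the mass of $\Delta\cap\{\nu_1\leq t\}$, and let $h(t)$ be $n!$ times the volume of the slice $\Delta\cap\{\nu_1=t\}$.
\begin{enumerate}
\item \cite{Gru60} A closed half-space containing the centroid of $\Delta$ contains more than $1/\e$ of its mass.
\item If $h(0)>0$, then $(n+1)\int_{-\infty}^0U(t)\,dt\leq nU(0)^2/h(0)$.
\item Let $P\in\Delta$, and let $\lambda$ be a continuous piecewise linear function which is positively homogeneous of degree one and nonnegative on $\Delta$. Then $(n+1)\langle\lambda\rangle\geq\langle\partial_P\lambda\rangle$, where $\partial_P$ is the derivative along the vector $P$.
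\end{enumerate}
\end{lem}

\begin{proof}
For (2) we may assume $U(0)>0$. By Brunn--Minkowski, $U^{1/n}$ is concave where it is positive. So $U(t)\leq U(0)\big(1+\frac{h(0)t}{nU(0)}\big)_+^n$ for $t\leq0$, and we integrate. For (3), the vector field $\lambda(\nu)(P-\nu)$ never points outward on $\partial\Delta$. Hence its divergence $\partial_P\lambda-(n+1)\lambda$ has nonpositive integral.
\end{proof}

\subsection{Upper bounds}

Let $X=(f=0)$ be a klt cubic $n$-fold, $L$ a hyperplane section, and $R=\bC[x_0,\dots,x_{n+1}]/(f)$. Since $-K_X\sim(n-1)L$, it is convenient to use
\[
\tau:=\frac{n-1}{n+1}\,\delta(X)=\inf_v\frac{A_X(v)}{(n+1)S(L;v)}.
\]

\begin{lem}\label{lem:hilbert}
Write $R=\bC[z_i]/(F_j)$ as a graded complete intersection. Assign weights to the $z_i$ such that the lowest weight parts of the $F_j$ form a regular sequence, and let $R'$ be the ring which they define. If $v(z_i)\geq\wt z_i$ for all $i$, then
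\[
(n+1)S(L;v)\geq\sum_i\frac{\wt z_i}{\deg z_i}-\sum_j\frac{\wt F_j}{\deg F_j}.
\]
Equality holds if $\gr_vR\cong R'$ as bigraded rings.
\end{lem}

\begin{proof}
The weights define a filtration of $R$ which is contained in that of $v$ and has associated graded ring $R'$. Differentiating the bigraded Hilbert series, we find that the total weights of the pieces $R'_m$ have generating function
\[
\frac{1-T^3}{(1-T)^{n+2}}\Big(\sum_i\frac{\wt z_i\cdot T^{\deg z_i}}{1-T^{\deg z_i}}-\sum_j\frac{\wt F_j\cdot T^{\deg F_j}}{1-T^{\deg F_j}}\Big).
\]
The pole at $T=1$ gives the formula.
\end{proof}

\begin{prop}\label{prop:upper}
If $X$ is klt, then $\rho(X)>1$ and $\tau\leq\min\big\{\frac{3\rho(X)-3}{3\rho(X)-1},\frac{2n_X}{2n_X+3}\big\}$.
\end{prop}

\begin{proof}
Let $w$ be a weight system with $w(f)>0$. For $M$ divisible, let $\fa$ be the ideal sheaf generated by the $x_i^{M/w_i}$ with $w_i>0$. Its zero locus is a nonempty linear space in $X$. By inversion of adjunction, tested on the monomial valuation of $\bP^{n+1}$ with weights $w$, we have $M\cdot\lct(X;\fa)\leq|w|-w(f)$. Rescaling a divisor which computes this threshold, we get a valuation $v$ on $X$ with
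\begin{equation}\label{eq:vw}
v(x_i)\geq w_i,\qquad 0<A_X(v)\leq|w|-w(f).
\end{equation}
Lemma \ref{lem:hilbert} gives $(n+1)S(L;v)\geq|w|-w(f)/3$. This proves $\rho(X)>1$ and the first bound.

For the second bound, take $p=[1:0:\dots:0]\in X$, singular if $X$ is singular. Write $f=x_0g+c$ with $c$ free of $x_0$. If $g=0$, then $\rho(X)\leq\frac{n+1}{3}$, and the first bound gives $\tau\leq\frac{n-2}{n}<\frac{2n-2}{2n+1}$. Assume $g\neq 0$. If $p$ is singular, let $w=(0,1,\dots,1)$ and take $v$ as in \eqref{eq:vw}. If $p$ is smooth with tangent hyperplane $(x_{n+1}=0)$, let $w=(0,1,\dots,1,2)$ and $v=\ord_p$. In both cases
\[
v(x_i)\geq w_i,\qquad A_X(v)\leq n_X,\qquad |w|=n_X+2,\qquad v(g)=v(c)\geq3.
\]
Write $R=\bC[x,y]/(g-y,\,x_0y+c)$, where $y$ has degree $2$ and weight $3$. The two equations have weights $2$ and $3$. A common factor of their lowest weight parts could only be $x_0$, and this would force $f$ to be reducible. So Lemma \ref{lem:hilbert} gives $(n+1)S(L;v)\geq|w|+\frac32-2=n_X+\frac32$.
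\end{proof}

The following lemma restates the classical description of non-canonical cubics.

\begin{lem}\label{lem:klt}
If $\rho(X)>1$, then $X$ is klt.
\end{lem}

\begin{proof}
If $f\in(x_1)$, $f\in(x_1,x_2)^2$ or $f\in(x_1,x_2,x_3)^3$ in some coordinates, then $\rho(X)\leq1$. Thus $X$ is integral and is not a cone over a plane curve. It is also normal. Indeed, an integral plane cubic has at most one singular point, so an $(n-1)$-dimensional component of the singular locus would be linear.

We show by induction on $n\geq2$ that a normal cubic which is not a cone over a plane curve is klt. For $n=2$ see \cite{BW79}. Let $n\geq3$. If $X$ has a triple point, then it is a cone over a cubic which is klt by induction, so $X$ is klt. Otherwise, let $p\in X$ and let $X'$ be a general hyperplane section through $p$. By Bertini, $X'$ is normal and is singular only at singular points of $X$. A double point of $X$ is a triple point of at most two hyperplane sections, and the hyperplanes through $p$ form a $\bP^n$. So $X'$ has no triple point. Hence $X'$ is klt, and $X$ is klt at $p$ by inversion of adjunction.
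\end{proof}

\subsection{A twisted slope inequality}

The next result is needed only for K-unstable cubics. Its proof follows \cite[Section 2]{DGP24}, with one additional term which vanishes along the foliation. See \cite{Dai26} for related results on pairs.

\begin{prop}\label{prop:slope}
Let $Y$ be an $n$-dimensional $\bQ$-Fano variety with $-K_Y\sim_{\bQ}rL$, where $L$ is a Weil divisor. Let $\phi$ be the rational map given by $|L|$, and assume that its general fibers have dimension $s$ with $0<s<n$. Let $\cF\subset T_Y$ be the saturated subsheaf $\ker d\phi$, and let $Z$ be the fixed part of $|L|$. Suppose that $\gamma\in(0,r)\cap\bQ$ satisfies
\[
A_Y(u)-\gamma\, u(|L|)\geq(r-\gamma)S(L;u)
\]
for all divisorial $u$. Then, with $\deg D:=(D\cdot L^{n-1})/L^n$, we have
\[
\deg c_1(\cF)\leq\frac{s(r-\gamma)}{n}+\gamma\deg Z.
\]
\end{prop}

\begin{proof}
Fix a small rational $\eta>0$ and a very ample multiple $pL$. Take general members $H_j\in|L|$ and $\Gamma_j\in|pL|$, and set
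\[
\Gamma=\frac1M\sum_{j=1}^M\Big(\gamma H_j+\frac\eta p\Gamma_j\Big).
\]
For any $u$, at most $\dim|L|$ of the $H_j$ have $u(H_j)>u(|L|)$, and at most $\dim|pL|$ of the $\Gamma_j$ have $u(\Gamma_j)>0$. By \eqref{eq:TS} we get $u(\Gamma)\leq\gamma u(|L|)+\frac CMS(L;u)$, with $C$ independent of $u$ and $M$. Put $c=r-\gamma-\eta$, so that $-(K_Y+\Gamma)\sim_{\bQ}cL$. For large $M$, the pair $(Y,\Gamma)$ is log Fano with $\delta(Y,\Gamma)>1$. So it has a K\"ahler--Einstein metric \cite{LTW22}, \cite[Theorem 1.6]{LXZ22}.

Let $\pi\colon Y'\to Y$ be a log resolution of $|L|$. Write $\pi^*(K_Y+\Gamma)=K_{Y'}+\sum b_iD_i$, where $b_i<1$. We call $D_i$ \emph{vertical} if it is the moving part of some $\pi^*H_j$. Choose sections $s_i$ defining $D_i$, and smooth metrics with curvature $\theta_i$. For vertical $D_i$ we take both to be pulled back by $\phi\circ\pi$. Let $\omega_0\in c_1(c\pi^*L)$ be the pullback of a K\"ahler form. The K\"ahler--Einstein equation reads
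\[
(\omega_0+dd^c\varphi)^n=\e^{-\varphi}\prod|s_i|^{-2b_i}dV,\qquad\Ric dV=\omega_0+\sum b_i\theta_i.
\]
Here $\varphi$ is bounded, and smooth outside $\bigcup D_i$ \cite{BBEGZ19}.

Fix a K\"ahler form $\omega'$ on $Y'$. As in \cite[\S2.1]{DGP24}, Demailly's regularization gives uniformly bounded smooth functions $\varphi_t$ such that $\alpha:=\omega_0+t\omega'+dd^c\varphi_t\geq0$, and $\varphi_t\to\varphi$ in $C^\infty_{\rm loc}$ outside $\bigcup D_i$ as $t\to0$. By Yau's theorem there are K\"ahler forms $\beta=\beta_{t,\epsilon}\in[\alpha]$ with
\[
\beta^n=C_{t,\epsilon}\,\e^{-\varphi_t}\prod(|s_i|^2+\epsilon)^{-b_i}dV,
\]
where $C_{t,\epsilon}\to1$ as $t,\epsilon\to0$. Put $\theta_{i,\epsilon}=\theta_i+dd^c\log(|s_i|^2+\epsilon)$. Then $\Ric\beta=\alpha-t\omega'+\sum b_i\theta_{i,\epsilon}$. Let $\cF'\subset T_{Y'}$ be the saturated subsheaf induced by $\cF$, and let $\tr_{\cF}$ denote the $\beta$-trace of the restriction of a $(1,1)$-form to $\cF'$. The Chern--Weil formula for subsheaves \cite[\S2.2]{DGP24} gives
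\begin{equation}\label{eq:CW}
n\,c_1(\cF')\cdot[\alpha]^{n-1}\leq\int\tr_{\cF}(\alpha)\,\beta^n+\sum b_i\int\tr_{\cF}(\theta_{i,\epsilon})\,\beta^n.
\end{equation}
We let $\epsilon\to0$ and then $t\to0$.

Let $a$ and $g$ be the arithmetic and geometric means of the eigenvalues of $\alpha$ with respect to $\beta$. We have $\int a\,\beta^n=[\alpha]^n\to(cL)^n$. Both $\alpha^n$ and $\beta^n$ converge pointwise to $(\omega_0+dd^c\varphi)^n$ outside $\bigcup D_i$, so $\liminf\int g\,\beta^n\geq(cL)^n$ by Fatou's lemma. Thus $\int(a-g)\beta^n\to0$. By homogeneity and compactness, for each $\kappa>0$ there is $C_\kappa$ such that every eigenvalue is at most $(1+\kappa)a+C_\kappa(a-g)$. Hence the first integral in \eqref{eq:CW} has upper limit at most $s(cL)^n$.

If $D_i$ is vertical, then $\theta_{i,\epsilon}$ is pulled back by $\phi\circ\pi$, so $\tr_{\cF}(\theta_{i,\epsilon})=0$. In general, put $g_\epsilon=\epsilon/(|s_i|^2+\epsilon)$. Then $\theta_{i,\epsilon}\geq g_\epsilon\theta_i\geq-Cg_\epsilon\omega'$, and therefore
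\[
-Cg_\epsilon\tr_\beta\omega'\leq\tr_{\cF}(\theta_{i,\epsilon})\leq\tr_\beta\theta_{i,\epsilon}+Cg_\epsilon\tr_\beta\omega'.
\]
For fixed $t$, the potentials of $\beta$ are bounded uniformly in $\epsilon$ by \cite{Kol98}. So $\int\big|\log|s_i|^2\big|\,\omega'\wedge\beta^{n-1}$ is bounded, by the Chern--Levine--Nirenberg inequality. As $g_\epsilon\leq\sqrt\epsilon+2\big|\log|s_i|^2\big|/|\log\epsilon|$, we get $\int g_\epsilon\,\omega'\wedge\beta^{n-1}\to0$. Hence all limit values of $\int\tr_{\cF}(\theta_{i,\epsilon})\beta^n$ lie between $0$ and $nD_i\cdot(c\pi^*L)^{n-1}$. In particular, exceptional divisors contribute nothing. The remaining $b_iD_i$ are effective, and their sum pushes forward to a divisor $\bQ$-linearly equivalent to $\gamma Z+\eta L$. Thus \eqref{eq:CW} yields $\deg c_1(\cF)\leq sc/n+\gamma\deg Z+\eta$. Now let $\eta\to0$.
\end{proof}

\section{Optimal degenerations}\label{sec:degen}

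From here through Proposition \ref{prop:noquadric}, we work under the assumptions of Theorem \ref{thm:linear}. Thus $n\geq3$ and
\begin{equation}\label{eq:assume}
\tau<\frac{2n_X}{2n_X+3}\leq\frac{2n}{2n+3}\leq\frac{n-1}{n}.
\end{equation}
In particular $\delta(X)<\frac{n+1}{n}$, and Theorem \ref{thm:known}(3) applies to $v=\ord_E$. Let $G=\gr_vR$, a domain graded by degree and by weight. Let $\cY\to\bA^1_t$ be the special test configuration of $v$, with central fiber the $\bQ$-Fano variety $Y=\Proj G$. For $h\in\bC(X)^*$ put $\bar h=(t^{-v(h)}h)|_Y$.

Choose coordinates $x_0,\dots,x_{n+1}$ compatible with the filtration of $R_1$ by $v$, with $v(x_0)=0$, and put $w_i=v(x_i)$. Their initial forms are a basis of $G_1$, which we denote by the same letters. Let $I\subset G_1$ be the subspace of weight zero. Take $L=(x_0=0)$, and let $\omega_X$ be a rational $n$-form on $X$ with divisor $-(n-1)L$.

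\begin{lem}\label{lem:Y}
There is an invariant ample $\bQ$-Cartier Weil divisor $L_Y=(x_0=0)$ on $Y$ with $G_m=H^0(Y,mL_Y)$ for all $m\geq0$. In particular $L_Y^n=3$. The residue $\omega_Y$ of $t^{-A_X(v)}\omega_X\wedge\frac{dt}t$ along $Y$ is a semi-invariant rational form with divisor $-(n-1)L_Y$.
\end{lem}

\begin{proof}
Let $\cL$ be the closure of $L\times\bG_m$. The displayed form on $\cY$ has divisor $-Y-(n-1)\cL$. So $\cL$ is $\bQ$-Cartier, and the last statement holds for $L_Y=\cL|_Y$ by adjunction. The space $H^0(\cY,m\cL)$ is the Rees module of $R_m$. As in \cite[Theorem 3.1]{Liu22}, the sheaf $\cO_{\cY}(m\cL)$ is Cohen--Macaulay by \cite[Corollary 5.25]{KM98}, so it restricts to $\cO_Y(mL_Y)$. Restriction of sections is surjective by Kawamata--Viehweg vanishing.
\end{proof}

The \emph{log order} of a rational top form along a prime divisor on a smooth model is its order plus one. We extend this to divisorial valuations by scaling.

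\begin{defn}
A \emph{graded valuation} is a divisorial valuation $u$ of $\bC(Y)$ together with a real number $u(x_0)$. For $h\in G_m$ we put $u(h)=u(h/x_0^m)+mu(x_0)$, and we let $u(I)$ be the least value of $u$ on $I$. Let $a(u)$ be the log order of $\omega_Y$ at $u$ plus $(n-1)u(x_0)$. Let $\sigma(u)$ be $n+1$ times the limit of the averages of $u/m$ over compatible bases of $G_m$.
\end{defn}

Put
\[
\gamma:=(n-1)(1-\delta(X))=n-1-(n+1)\tau.
\]
Then $a(u)-\gamma u(I)-\tau\sigma(u)$ does not depend on $u(x_0)$. For the choice $u(x_0)=u(L_Y)$ we have $a(u)=A_Y(u)$ and $\sigma(u)=(n+1)S(L_Y;u)$.

\begin{prop}\label{prop:ineq}
Every $\bG_m$-invariant graded valuation $u$ satisfies
\begin{equation}\label{eq:ineq}
a(u)-\gamma\,u(I)\geq\tau\,\sigma(u).
\end{equation}
\end{prop}

\begin{proof}
We may take $u(x_0)=0$. The field of invariants of $\bC(Y)$ is $\bC(E)$. The restriction of $u$ to it is $c\cdot\ord_F$ for some $c\geq0$ and some divisor $F$ over $E$. Choose a smooth model of $X$ on which $E$ is smooth and $F$ is a prime divisor on $E$. At a general point of $F$ take local coordinates $y_1,\dots,y_n$ with $E=(y_1=0)$ and $F=(y_1=y_2=0)$. Let $\nu$ be the associated lexicographic valuation, and let $\Delta$ be the Okounkov body of the spaces of functions $R_m/x_0^m$.

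Put $b=u(\bar y_1)$ and $\lambda=b\nu_1+c\nu_2$. Since $u$ is invariant, it is the monomial valuation in $\bar y_1,\bar y_2$ with weights $(b,c)$. Thus $u(\bar h)=\lambda(\nu(h))$ for $h\in\bC(X)^*$. A basis of $R_m$ with distinct values of $\nu$ gives a basis of $G_m$ compatible with $u$. Hence $\sigma(u)=(n+1)\langle\lambda\rangle$.

For small rational $\epsilon>0$, let $v_\epsilon$ be the monomial valuation in $y_1,y_2$ with weights $(1+\epsilon b,\epsilon c)$. For each fixed $h\in\bC(X)^*$ and all small $\epsilon$,
\begin{equation}\label{eq:perturb}
v_\epsilon(h)=v(h)+\epsilon\,u(\bar h).
\end{equation}
Applying this to the functions $x_i/x_0$ gives $v_\epsilon(L)=-\epsilon u(I)$. Write $\omega_X=h\bigwedge d\log y_i$, so that $\omega_Y=\pm\bar h\bigwedge d\log\bar y_i$. The log order of such a form at a monomial valuation is the value of its coefficient. So \eqref{eq:perturb} gives
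\begin{equation}\label{eq:Aeps}
A_X(v_\epsilon)=A_X(v)+\epsilon\big(a(u)-(n-1)u(I)\big).
\end{equation}

Let $g_\epsilon$ be the concave transform of $v_\epsilon$ on $\Delta$. We have $v_\epsilon\geq(1+\epsilon b)v$ on functions regular along $F$, and $v_\epsilon(L)=O(\epsilon)$. Hence $g_\epsilon\geq\nu_1-C\epsilon$ for a constant $C$. A compact subset of the interior of $\Delta$ lies in the convex hull of finitely many points $\nu(h)/m$. By \eqref{eq:perturb} and concavity, $g_\epsilon\geq\nu_1+\epsilon\lambda$ on this subset for small $\epsilon$. Exhausting $\Delta$ by such subsets gives $\langle g_\epsilon\rangle\geq\langle\nu_1\rangle+\epsilon\langle\lambda\rangle+o(\epsilon)$. As $S(L;v_\epsilon)=\langle g_\epsilon\rangle+v_\epsilon(L)$, we obtain
\begin{equation}\label{eq:Seps}
(n+1)S(L;v_\epsilon)\geq(n+1)S(L;v)+\epsilon\big(\sigma(u)-(n+1)u(I)\big)+o(\epsilon).
\end{equation}
The function $A_X-\tau(n+1)S(L;\cdot)$ is nonnegative and vanishes at $v$. So \eqref{eq:Aeps} and \eqref{eq:Seps} imply \eqref{eq:ineq}.
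\end{proof}

\begin{prop}\label{prop:noninv}
Inequality \eqref{eq:ineq} also holds for non-invariant $u$ if $\gamma>0$, or if the center of $u$ is not contained in $\Bs I$.
\end{prop}

\begin{proof}
Use the normalization $u(x_0)=u(L_Y)$. Put $\gamma_+=\max\{\gamma,0\}$. Let $Y^\circ=Y$ if $\gamma>0$, and $Y^\circ=Y\setminus\Bs I$ otherwise. Let $\bG_m$ act so that a section of weight $j$ pulls back to $t^j$ times itself. The weights are nonnegative and $I$ has weight zero, so $\lim_{t\to0}t\cdot y\in Y^\circ$ for every $y\in Y^\circ$.

Fix $0<c<(n+1)\tau$, and take $m$ so large and divisible that $cS_m\leq(n+1)\tau S$. Choose a basis of $G_m$ compatible with $u$ and with the increasing filtration by weight. Let $D$ be its basis type divisor. The top weight components again form a basis, and they define the invariant basis type divisor $D_0=\lim_{t\to0}t\cdot D$. Applying Proposition \ref{prop:ineq} on an equivariant log resolution, we see that $(Y,\gamma_+I+cD_0)$ is log canonical on $Y^\circ$.

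Let $y\in Y^\circ$. Log canonicity is open in families, so $(Y,\gamma_+I+c\,t\cdot D)$ is log canonical at $t\cdot y$ for small $t$. As $I$ is invariant, $(Y,\gamma_+I+cD)$ is log canonical at $y$. Thus $A_Y(u)-\gamma u(I)\geq cS_m(L_Y;u)$. Let $m\to\infty$ and then $c\to(n+1)\tau$.
\end{proof}

\section{The image of the limiting hyperplane system}

Let $B\subset G$ be the subalgebra generated by $G_1$, and let $\phi\colon Y\dashrightarrow W=\Proj B\subset\bP^{n+1}$ be the map given by $|L_Y|$. The variety $W$ is integral and nondegenerate. Put $k=\dim W\geq1$ and $s=n-k$, so that $\deg W\geq s+2$. In this section we prove that $s=0$.

Let $W'\to W$ be a resolution, and let $H$ be the pullback of the hyperplane class. The following adjunction argument is standard; compare \cite[Chapter 2]{LX26}.

\begin{lem}\label{lem:adjoint}
We have $h^0(K_{W'}+kH)\geq\deg W-1$. If $k=1$ or $h^0(K_{W'}+(k-1)H)=0$, then $W$ has minimal degree $s+2$.
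\end{lem}

\begin{proof}
Cut by general hyperplanes to get smooth varieties $W'=W_k\supset\dots\supset W_1=C$. Since $Y$ is $\bQ$-Fano, $H^1(\cO_{W'})=0$. By Kawamata--Viehweg vanishing, $H^1(\cO_{W_j})=0$ for $j\geq2$. The restriction
\[
H^0(K_{W_j}+pH)\to H^0(K_{W_{j-1}}+(p-1)H)
\]
is surjective for $p\geq2$ by the same vanishing, and for $(j,p)=(2,1)$ by Serre duality. Hence $h^0(K_{W'}+kH)\geq h^0(K_C+H)\geq\deg W-1$, and $h^0(K_{W'}+(k-1)H)\geq g(C)$. Under the second hypothesis we get $C\cong\bP^1$. Then $k+\deg W=h^0(W',H)\leq h^0(Y,L_Y)=n+2$.
\end{proof}

\begin{prop}\label{prop:s1}
We have $s\neq1$.
\end{prop}

\begin{proof}
Suppose $k=n-1$. By Lemma \ref{lem:adjoint} there are independent sections $\eta_1,\eta_2$ of $K_{W'}+kH$. We view them as rational $k$-forms with poles bounded by $k\cdot(x_0=0)$. Their pullbacks to $Y$ have poles bounded by $(n-1)L_Y$ in codimension one. So $\iota_{\xi_i}\omega_Y=\phi^*\eta_i$ defines global vector fields $\xi_i$ on $Y$. They are tangent to the fibers of $\phi$, and $\xi_2=\psi\xi_1$ for the nonconstant function $\psi=\eta_2/\eta_1\in\bC(W)$.

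Let $C$ be the normalization of a component of a very general fiber. The $\xi_i$ act linearly in a pluri-anticanonical embedding of $Y$, and they induce nonzero vector fields on $C$. Hence $C\cong\bP^1$. Suppose that $\xi_1|_C$ has two simple zeros, with eigenvalues $\pm\lambda$. A nonzero integer multiple of $\lambda$ is then a difference of eigenvalues of the linear action of $\xi_1$. So $\lambda$ lies in a fixed countable set. The same holds for $\psi(C)\lambda$, by considering $\xi_2$. This is impossible because $C$ is very general. Thus $\xi_1|_C$ has a double zero, and the dual form $\omega_Y/\eta_1$ has a double pole on $C$.

It follows that on an equivariant resolution of $\phi$ there is a prime divisor $D$ which dominates $W$ and along which $\omega_Y$ has a double pole. It is invariant because $\omega_Y$ is semi-invariant. Let $u=\ord_D$ with $u(x_0)=0$. Then $a(u)=-1$, and $u$ vanishes on all nonzero homogeneous elements of $B$. In particular $u(I)=0$.

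Take an Okounkov body of $G$ with $\nu_1=u$. It has mass $3$. Its slice $\{\nu_1=0\}$ contains the $\dim B_m$ points of $\frac1m\nu(B_m\setminus0)$. So $h(0)\geq n\deg W\geq3n$. By Lemma \ref{lem:convex}(2),
\[
\sigma(u)\geq-\frac{n+1}{3}\int_{-\infty}^0U(t)\,dt\geq-\frac{nU(0)^2}{3h(0)}\geq-1.
\]
Now \eqref{eq:ineq} gives $\tau\geq1$, contrary to \eqref{eq:assume}.
\end{proof}

\begin{prop}\label{prop:general}
If $s\geq2$, then $\tau\leq\frac{k}{k+2}\leq\frac{n-2}{n}$. In particular $\gamma>0$.
\end{prop}

\begin{proof}
Let $y\in Y$ be a general point. Choose functions $t_1,\dots,t_k\in G_1/x_0$ which are local coordinates on $W$ at $\phi(y)$, and complete them to local coordinates $t_1,\dots,t_n$ at $y$. Let $u$ be the order of vanishing along the fiber $(t_1=\dots=t_k=0)$ through $y$, with $u(x_0)=0$. By Proposition \ref{prop:noninv} we have $k\geq\tau\sigma(u)$. So it suffices to show that $\sigma(u)\geq k+2$.

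Define the lowest term of a power series as follows. First minimize the degree in $t_1,\dots,t_k$. Then take the lexicographically largest exponent in these variables, and finally the lexicographically smallest in the other variables. The resulting Okounkov body $\Delta$ lies in $\bR^n_{\geq0}$, and $\sigma(u)=(n+1)\langle\nu_1+\dots+\nu_k\rangle$.

The space $G_1/x_0$ consists of power series in $t_1,\dots,t_k$. So it gives $n+2$ points of $\Delta\cap\bZ^k$, namely $0$, the unit vectors $e_1,\dots,e_k$, and $s+1\geq3$ exponents of degree at least two. Make a general linear change of $t_1,\dots,t_k$, and apply Galligo's theorem \cite[Theorem 15.20]{Eis95} to the space of initial forms of each degree. Then this set of exponents is closed under replacing a summand $e_j$ by $e_i$ with $i<j$. So it contains one of the following:
\[
\text{(i) } je_1\text{ with }j\geq3;\qquad\text{(ii) }2e_1,\ 2e_2;\qquad\text{(iii) }2e_1,\ e_1+e_2,\ e_1+e_3.
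\]
By Lemma \ref{lem:convex}(3), $je_i\in\Delta$ implies $(n+1)\langle\nu_i\rangle\geq j$. This settles (i) and (ii).

In case (iii), for $i=2,3$ put $m_i=\min\{\nu_1,\nu_i\}$, and let $\chi_i$ be the indicator function of $\{\nu_i>\nu_1\}$. Apply Lemma \ref{lem:convex}(3) to the following five pairs $(P,\lambda)$, where $i=2,3$:
\[
\begin{array}{c|ccc}
P&e_1+e_i&e_i&2e_1\\ \hline
\lambda&\frac32m_i&\nu_i-m_i&\nu_1-\frac12(m_2+m_3)\\[2pt]
\partial_P\lambda&\frac32&\chi_i&2-\chi_2-\chi_3
\end{array}
\]
The five functions add up to $\nu_1+\nu_2+\nu_3$, and the five derivatives add up to $5$. Hence $(n+1)\langle\nu_1+\nu_2+\nu_3\rangle\geq5$, and again $\sigma(u)\geq k+2$.
\end{proof}

\begin{prop}\label{prop:s0}
The variety $W$ is a hypersurface.
\end{prop}

\begin{proof}
Otherwise $s\geq2$ and $\gamma>0$, by the last two propositions. Put $\theta=(n-1-\gamma)/n<1$. Since $u(|L_Y|)\leq u(I)$, Proposition \ref{prop:noninv} gives
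\begin{equation}\label{eq:twisted}
A_Y(u)-\gamma\,u(|L_Y|)\geq n\theta\,S(L_Y;u)
\end{equation}
for all divisorial $u$. So Proposition \ref{prop:slope} applies, and we use its notation. If $Z\neq0$, then \eqref{eq:twisted} for a component of $Z$ shows that $\gamma<1$. In all cases, therefore, $\deg c_1(\cF)\leq s\theta+\deg Z$.

We pull back divisors from $W'$ to $Y$ over the open set where the map is defined. Then $\phi^*H\sim L_Y-Z$. Taking the determinant of $d\phi$ shows that $c_1(\cF)+K_Y-\phi^*K_{W'}$ is effective. Hence, if $K_{W'}+pH\sim_{\bQ}\Lambda$ with $p\geq1$, then
\begin{equation}\label{eq:slopeW}
n-1-p+\deg\phi^*\Lambda\leq s\theta.
\end{equation}
For $k\geq2$ this shows that $K_{W'}+(k-1)H$ is not effective, since otherwise $s\leq s\theta$. By Lemma \ref{lem:adjoint}, $W$ has minimal degree. By \cite{EH87} it is a rational normal scroll or the Veronese surface, or a cone over one of these.

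In the scroll case take for $W'$ the projective bundle over $\bP^1$, with fiber $F$. Then $K_{W'}+kH\sim sF$. Put $d=\deg\phi^*F$, and let $F_1$ be a component of $\phi^*F$ for general $F$. On a resolution of $Y\dashrightarrow\bP^1$, the pullbacks of $L_Y$ and $F$ are nef. So the Morse inequality \cite[Theorem 2.2.15]{Laz04} gives $\vol(L_Y-tF_1)\geq3(1-ndt)$, whence $S(L_Y;F_1)\geq\frac1{2nd}$. Now \eqref{eq:twisted} gives $d\geq\theta/2$, and \eqref{eq:slopeW} gives $s-1\leq s\theta/2<s/2$. This contradicts $s\geq2$.

In the Veronese case $s=2$ and $n\geq4$. Take for $W'$ the projective bundle of $\cO(2)\oplus\cO^{k-2}$ over $\bP^2$, and let $l$ be the pullback of a general line. Then $K_{W'}\sim-(k-1)H-l$, and $H-2l$ is effective. So \eqref{eq:slopeW} with $p=k-\frac12$ gives $\theta\geq\frac34$. On the other hand, a member of $|L_Y|$ vanishes doubly along a component of $\phi^*l$. By \eqref{eq:TS} and \eqref{eq:twisted} we get $\theta\leq\frac{n+1}{2n}<\frac34$, a contradiction.
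\end{proof}

\section{Quadric images and the proofs of the main results}

Put $f_0=\ini_wf$. Since $f=0$ in $R$, the cubic $f_0$ vanishes on $W$. By Proposition \ref{prop:s0}, either $W=(f_0=0)$, or $W=(q=0)$ is an integral quadric and $f_0=\ell q$ with $\ell$ linear. In the second case $\ell$ and $q$ are homogeneous for $w$.

\begin{lem}\label{lem:hyper}
We have $A_X(v)=|w|-w(f)$. If $W$ is a quadric, then $B\subset G\subset B[\ell^{-1}]$, the map $\phi$ is birational, and $\omega_Y=\frac{x_0}{\ell}\omega_W$ for a form $\omega_W$ on $W$ with divisor $-n\cdot(x_0=0)$.
\end{lem}

\begin{proof}
We may assume that the equation of $W$ involves $x_{n+1}$. Set $x_0=1$. Up to a scalar, $\omega_X=dx_1\wedge\dots\wedge dx_n/\partial_{n+1}f$. On $\cY$ put $y_i=t^{-w_i}x_i$. Then
\[
\omega_X\wedge\frac{dt}t=t^{|w|-w(f)}\,\frac{dy_1\wedge\dots\wedge dy_n}{\partial_{n+1}f_0(y)+O(t)}\wedge\frac{dt}t.
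\]
On $Y$ the functions $y_1,\dots,y_n$ are algebraically independent and $\partial_{n+1}f_0(y)\neq0$. This gives the value of $A_X(v)$. It also gives $\omega_Y$, because $\partial_{n+1}f_0=\ell\,\partial_{n+1}q$ on a quadric $W$.

Let $W$ be a quadric, and let $h$ be a homogeneous polynomial not divisible by $f$. If $q\nmid\ini_wh$, then the initial form of $h$ in $G$ is $\ini_wh\in B$. If $\ini_wh=qh'$, then $h_1=\ell h-fh'$ equals $\ell h$ in $R$, and $0\leq v(h_1)-w(h_1)<v(h)-w(h)$. Induction on this integer gives $G\subset B[\ell^{-1}]$.
\end{proof}

In the next three propositions we suppose that $W$ is a quadric. Let $D$ be a component of $W\cap(\ell=0)$. The order of vanishing of sections along $D$ is an invariant graded valuation $u$, and $u\geq0$ on $B$. By Lemma \ref{lem:hyper}, $a(u)=1-u(\ell)$. So \eqref{eq:ineq} becomes
\begin{equation}\label{eq:D}
-\gamma\,u(I)\geq\tau\sigma(u)+u(\ell)-1.
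\end{equation}
Take an Okounkov body $\Delta$ of $G$, translated so that $\nu_1=u$. Let $V(t)=3-U(t)$ be the mass of $\Delta\cap\{\nu_1\geq t\}$. Since $B$ has degree $2$, we have $V(0)\geq2$. Thus $U(0)\leq1<3/\e$, and Lemma \ref{lem:convex}(1) gives $\sigma(u)>0$. By \eqref{eq:D}, $\gamma<0$ and $u(I)>0$.

\begin{prop}\label{prop:point}
The divisor $W\cap(\ell=0)$ is reduced, and $I=\bC\ell$.
\end{prop}

\begin{proof}
Suppose that $W\cap(\ell=0)=2D$. Since $B$ is normal and $G\subset B[\ell^{-1}]$, the elements of $G$ with $u\geq2j$ are those of $\ell^jB$, for each $j\geq0$. Hence $V(t)=2(1-t/2)^n$ on $[0,2]$, so $U(0)=1$ and $h(0)=n$. By Lemma \ref{lem:convex}(2),
\[
\sigma(u)=\frac{n+1}3\Big(\int_0^\infty V\,dt-\int_{-\infty}^0U\,dt\Big)\geq\frac43-\frac13=1.
\]
A nonzero linear form vanishes to order at most $2$ along $D$. So \eqref{eq:D} gives $-2\gamma\geq\tau+1$. This means $\tau\geq\frac{2n-1}{2n+1}>\frac{2n}{2n+3}$, contrary to \eqref{eq:assume}.

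Therefore $W\cap(\ell=0)$ is reduced, and it spans the hyperplane $(\ell=0)$. As $I$ vanishes on each of its components, $I=\bC\ell$.
\end{proof}

We may now take $\ell=x_0$, and we have $w_i>0$ for $i>0$. Write $f=x_0g+c$ with $c$ free of $x_0$. Here $c\neq0$, since $f$ is irreducible. Put
\[
d_2=w(g),\qquad d_3=w(c),\qquad q_0=q|_{x_0=0},\qquad c_0=\ini_wc.
\]
Then $\ini_wg=q$, $q_0\neq0$, and $0<d_2<d_3$.

We may assume that $q_0\nmid c_0$. Indeed, if $c_0=\lambda q_0$, then the linear form $\lambda$ has positive weight. Replacing $x_0$ by $x_0+\lambda$ preserves the weights and $f_0$, and it increases $w(c)$. This can happen only finitely many times.

It follows that $c_0\neq0$ in $B$. So $v(g)=v(c)=d_3$, and the initial form of $g$ in $G_2$ is $-c_0/x_0$. Sending $y$ to this element defines a bigraded homomorphism
\[
G':=\bC[x_0,\dots,x_{n+1},y]/(q,\ x_0y+c_0)\longrightarrow G,
\]
where $y$ has degree $2$ and weight $d_3$. The ring $G'$ is a complete intersection with the same Hilbert function as $G$. Since $G'[x_0^{-1}]=B[x_0^{-1}]$, the kernel $J$ consists of the elements killed by a power of $x_0$.

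\begin{prop}\label{prop:ci}
The homomorphism $G'\to G$ is an isomorphism.
\end{prop}

\begin{proof}
If $q_0$ and $c_0$ are coprime, then $x_0$ is a nonzerodivisor on the Cohen--Macaulay ring $G'$. So $J=0$, and we conclude by comparing Hilbert functions.

Suppose that they are not coprime. By Proposition \ref{prop:point}, $q_0$ is not a square. So we can write
\[
q=x_0z+x_1x_2,\qquad c_0=x_1c_1,\qquad x_2\nmid c_1,
\]
with $z,x_1,x_2$ homogeneous for $w$. As $z\neq0$ has weight $w_1+w_2$, it is independent of $x_0,x_1,x_2$. Take $D=(x_0=x_1=0)$, so that $u(x_0)=u(x_1)=1$ and $u(y)\geq0$. We claim that $\sigma(u)\geq1$. Then \eqref{eq:D} gives $-\gamma\geq\tau$, that is, $\tau\geq\frac{n-1}n$. This contradicts \eqref{eq:assume}.

The only associated prime of $G'$ containing $x_0$ is $\fp=(x_0,x_1)$. So a power of $\fp$ kills $J$, and $J\cap\fp^j=0$ for $j\gg0$ by Artin--Rees. Hence, for large $j$, the ideal $\fp^j$ injects into the part of $G$ where $u\geq j$. The $\fp$-adic initial forms $q$ and $x_0y+x_1(c_1|_{x_1=0})$ form a regular sequence. So $\fp^j/\fp^{j+1}$ has as Hilbert series the coefficient of $a^j$ in
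\[
\frac{(1-aT^2)(1-aT^3)}{(1-aT)^2(1-T)^n(1-T^2)}.
\]
For $j\geq1$ this coefficient is
\[
T^j\Big(\frac j{(1-T)^{n-1}}+\frac{1+T+T^2}{(1+T)(1-T)^n}\Big).
\]
Summing over $j\geq tm$ in degree $m$ and letting $m\to\infty$, we find
\[
V(t)\geq V_0(t):=\tfrac52(1-t)^n+nt(1-t)^{n-1}\qquad(0\leq t\leq1).
\]
The function $V_0$ is decreasing and convex. With $t_0=\frac1{n+1}$, it satisfies
\[
V_0(0)=\tfrac52,\qquad V_0(t_0)=\tfrac72\big(\tfrac n{n+1}\big)^n<\tfrac32<3-\tfrac\e2,\qquad\int_0^1V_0\,dt=\tfrac72t_0.
\]

The claim says that $\int_\Delta\nu_1\geq3t_0$. This is clear if $U(0)=0$. Otherwise, since $\sigma(u)>0$, there is $t_1>0$ such that $\nu_1$ has mean zero on $\Delta\cap\{\nu_1\leq t_1\}$. Lemma \ref{lem:convex}(1) for this body gives $U(t_1)\leq\e\,U(0)\leq\e/2$. Therefore
\[
\int_\Delta\nu_1=\int_0^\infty\min\{V(t),V(t_1)\}\,dt\geq\int_0^1\min\{V_0(t),3-\tfrac\e2\}\,dt\geq\frac72t_0-\frac{\e-1}4t_0>3t_0.
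\]
In the second inequality, the region removed from under the graph of $V_0$ lies in a triangle of base $t_0$ and height $\frac{\e-1}2$, by convexity. This proves the claim.
\end{proof}

\begin{prop}\label{prop:noquadric}
The variety $W$ cannot be a quadric.
\end{prop}

\begin{proof}
Put $A=A_X(v)$ and $d=d_3-d_2>0$. By Lemmas \ref{lem:hyper} and \ref{lem:hilbert} and Proposition \ref{prop:ci},
\[
A=|w|-d_2,\qquad(n+1)S(L;v)=|w|+\frac{d_3}2-\frac{d_2}2-\frac{d_3}3=A+\frac{4d_3-3d}6.
\]
Define $\kappa>0$ by $\tau=\frac{3\kappa}{3\kappa+2}$. Since $v$ computes $\tau$, we have $A=\kappa(d_3-\frac34d)$. Assumption \eqref{eq:assume} says that $\kappa<\frac49n_X$, and Proposition \ref{prop:upper} says that $\rho(X)\geq1+\kappa$. We construct a weight system which contradicts the last inequality.

Let $\mu=\min\{d,w_1,\dots,w_{n+1}\}\in(0,d]$ and $N=d_3-3\mu$. Since $q_0$ and $c$ are nonzero, $d_2\geq2\mu$ and $N\geq0$. Put $b=0$ if $X$ is singular, and $b=\max\{0,2\mu-d\}$ if $X$ is smooth. If $X$ is smooth, then $g=x_0z+g'$ with $z$ and $g'$ free of $x_0$, where $z\neq0$ and $w(z)\geq d_2$. After a change of coordinates preserving the filtration, we may then assume that $z=x_{n+1}$. Set
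\[
w'=(d-\mu,\ w_1-\mu,\ \dots,\ w_n-\mu,\ w_{n+1}-\mu-b).
\]
If $b=0$, then $w'$ is a weight system with $w'(f)\geq N$. If $b>0$, then $w_{n+1}\geq d_2>\mu$, so one of the other entries of $w'$ is zero. Moreover $w'_{n+1}\geq d_2+d-3\mu=N$. So the monomials divisible by $x_{n+1}$ have weight at least $N$. The other monomials of $f$ come from $x_0g'+c$, and they also have weight at least $N$. In all cases, then, $w'$ is a weight system with
\[
w'(f)\geq N,\qquad|w'|=N+A-(n-1)\mu-b.
\]
Hence
\[
|w'|-(1+\kappa)N=(3\kappa-n+1)\mu-b-\tfrac34\kappa d.
\]
Regard the right side as a function of $\mu\in[0,d]$. If $X$ is singular, it is affine, with values $-\frac34\kappa d$ and $(\frac94\kappa-n+1)d$ at the endpoints. Both are negative. If $X$ is smooth, it is affine on $[0,\frac d2]$ and on $[\frac d2,d]$, and its values at $0$, $\frac d2$, $d$ are
\[
-\tfrac34\kappa d,\qquad\big(\tfrac34\kappa-\tfrac{n-1}2\big)d,\qquad\big(\tfrac94\kappa-n\big)d.
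\]
These are negative, because $\kappa<\frac{4n}9\leq\frac{2(n-1)}3$ for $n\geq3$. Thus $|w'|<(1+\kappa)N$. This gives $N>0$ and $\rho(X)<1+\kappa$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
By Propositions \ref{prop:s0} and \ref{prop:noquadric}, $W$ is the cubic $(f_0=0)$. So $B\subset G$ have the same Hilbert function, and $G=\bC[x]/(f_0)$. Thus the filtration of $v$ is the one defined by $w$, and $Y=(f_0=0)$. Lemmas \ref{lem:hyper} and \ref{lem:hilbert} give
\[
\tau=\frac{|w|-w(f)}{|w|-w(f)/3}.
\]
Since $\tau<1$, we have $w(f)>0$, and so $\tau\geq\frac{3\rho(X)-3}{3\rho(X)-1}$. By Proposition \ref{prop:upper} equality holds, and $w$ computes $\rho(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The criterion for being klt and the upper bound for $\delta(X)$ are Proposition \ref{prop:upper} and Lemma \ref{lem:klt}. If $\delta(X)=\delta_{\rm pt}(X)$, the upper bound is an equality. Otherwise $\delta(X)<\delta_{\rm pt}(X)\leq\frac{n+1}n$, so some prime divisor computes $\delta(X)$ by Theorem \ref{thm:known}(3). The preceding proof then gives $\tau=\frac{3\rho(X)-3}{3\rho(X)-1}$.
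\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) The statements on semistability and stability follow from Theorems \ref{thm:main} and \ref{thm:known}(1). For polystability we use Theorem \ref{thm:known}(2).

Suppose that $X$ is GIT polystable. A nontrivial special test configuration with K-semistable central fiber $Y$ has vanishing Futaki invariant. So it comes from a divisor computing $\delta(X)=1$. By Theorem \ref{thm:linear}, $Y=(\ini_wf=0)$ with $3|w|=(n+2)w(f)$. Then $\ini_wf$ lies in the closure of the $\mathrm{SL}_{n+2}$-orbit of $f$, so $Y\cong X$.

Conversely, suppose that $X$ is K-polystable. It is GIT semistable, so a one-parameter subgroup degenerates it to a GIT polystable cubic $Y$. As $Y$ is K-semistable, $Y\cong X$. This isomorphism is linear, since $\cO(1)$ generates both Picard groups.

(2) This follows from Theorem \ref{thm:linear}, because $\delta_{\rm pt}(X)>1$.

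(3) We show that $\rho(X)\geq1+\frac n3$. For $n\leq4$ this is at least $1+\frac49(n-1)$, so Theorem \ref{thm:main} gives $\delta(X)=\frac{2n+2}{2n+1}$. Let $w$ be a weight system with $w(f)=1$ and $0=w_0\leq\dots\leq w_{n+1}$. Let $p_j$ be the coordinate points, and let $\Lambda\subset X$ be the span of those with $w_j<\frac13$.

Suppose first that $X$ is smooth along $\Lambda$. If $w_j<\frac13$, then at least $j+1$ partial derivatives of $f$ are nonzero on the span of $p_0,\dots,p_j$. So $w_{n+1-j}\geq1-2w_j$. It follows that $w_{n+1}\geq1$, and that $w_j+w_{n+1-j}\geq\frac23$ for $1\leq j\leq n$. Thus $|w|\geq1+\frac n3$.

If $p_0$ is a node, then $f=x_0q+c$ with $q$ nondegenerate in the other variables. So $|w|\geq\frac{n+1}2\geq1+\frac n3$.

In the remaining case $p_0$ is a smooth point, so $w_{n+1}\geq1$, and $\Lambda$ contains a node. After a triangular change of coordinates preserving the filtration, the node is some $p_i$ with $w_i<\frac13$. Then $f=x_iq+c$, with $q$ nondegenerate in the other variables. So their weights $u_0\leq\dots\leq u_n=w_{n+1}$ satisfy $u_j+u_{n-j}\geq1-w_i$. Hence
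\[
|w|\geq1+w_i+\frac{n-1}2(1-w_i)\geq1+\frac n3.\qedhere
\]
\end{proof}

\end{document}
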